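\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Hc}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Analytic interfaces and uniform estimates]{Analytic Interfaces and Uniform Estimates for Fully Degenerate Monge-Amp\`ere Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study non-negative convex solutions of
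\begin{equation*}
\begin{cases}
\det D^2 f=f^p\,\chi_{\{f>0\}} &\text{in $\Omega\subset\R^n$}\\
f=\vp>0 &\text{on $\partial\Omega$}
\end{cases}
\end{equation*}
for $n\ge2$ and $-1<p<n$, the whole range in which $f$ can vanish on an open set. The set $\{f=0\}$ is shown to be empty, a point, or a uniformly convex body with real analytic boundary, across which the pressure $f^{(n-p)/(n+1)}$ continues analytically. All derivatives of the pressure obey one scale invariant estimate, whose constant does not depend on the size or the shape of $\{f=0\}$. In particular, the optimal H\"older estimate for $f$ stays uniform as the free boundary disappears.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain and let $\vp$ be positive on $\partial\Omega$. This paper is about the regularity of non-negative convex functions $f\in C(\overline\Omega)$ which satisfy
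\begin{equation}\label{MA}
\begin{cases}
\det D^2 f=f^p\,\chi_{\{f>0\}} &\text{in $\Omega$}\\
f=\vp &\text{on $\partial\Omega$}
\end{cases}\tag{MA}
\end{equation}
in the sense of Alexandrov. Equations of this type appear in the $L_p$ Minkowski problem when the origin lies on the boundary of the unknown body (cf. \cite{CW}, \cite{JTX1}). At the vanishing set $\Lambda(f)=\{f=0\}$ the equation is degenerate if $p>0$ and singular if $p<0$. The boundary $\Gamma(f)=\partial\Lambda(f)$ is the free boundary, or interface.

For $p=0$, \eqref{MA} is the obstacle problem of Savin \cite{Sa}, who proved that the interface is $C^{1,1}$ and uniformly convex. Its analyticity is due to G\'alvez, Jim\'enez and Mira \cite{GJM} for $n=2$, and to Huang, Tang and Wang \cite{HTW} for all $n$.

For $n=2$ and $0<p<2$, Daskalopoulos and Lee \cite{DL} constructed a solution with $C^\infty$ interface, assuming that some classical super-solution vanishes on a domain. Their estimates depend on the radius of a ball contained in $\Lambda(f)$. For all $n$ and $0\le p<n$, Jin, Tu and Xiong \cite{JTX1} proved existence, uniqueness, and $C^{2,\alpha}$ regularity of the strictly convex part of the interface. The behavior at an isolated zero, left open in \cite{DL}, was recently determined for $0<p<n$ by Jin, Mooney, Sen, Tu and Xiong \cite{JMSTX}. They use a monotonicity formula which Mooney and Sen \cite{MS} had found for $n=2$.

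These works deal separately with three situations:
\begin{enumerate}[i.]
\item $\Lambda(f)$ is empty;
\item $\Lambda(f)$ is a convex body, that is, it has interior points;
\item $\Lambda(f)$ is a single point $P_0$.
\end{enumerate}
The model for (iii) is the homogeneous solution $c_*|x|^\gamma$, while in case (ii) radial solutions grow like $\dist(\cdot,\Lambda(f))^q$. Here
\[
\gamma=\frac{2n}{n-p},\qquad q=\frac{n+1}{n-p}.
\]
As in \cite{DL}, we therefore work with the \emph{pressure}
\begin{equation}\label{pressure}
g=q^{\frac n{n+1}}f^{\frac1q}.
\end{equation}
We write $\mathcal C^\kappa$ for $C^{k,\alpha}$, where $\kappa=k+\alpha$ and $0<\alpha\le1$. Our first result is the following.

\begin{thm}\label{thm-main}
Let $n\ge2$ and $-1<p<n$. Let $\Omega$ be bounded, smooth and strictly convex, and let $\vp\in C^2(\partial\Omega)$ be positive. Then \eqref{MA} has a solution, which is unique if $p\ge0$. Every solution is real analytic in $\{f>0\}$ and falls under one of the cases {\rm (i)--(iii)}.

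In case {\rm (ii)}, $\Gamma(f)$ is a real analytic hypersurface with positive principal curvatures, and $g|_{\{f>0\}}$ extends analytically across it with non-vanishing gradient. Hence $f\in\mathcal C^q_{\rm loc}(\Omega)$, and the exponent $q$ is optimal. This case occurs whenever $\max\vp\le c(n,p)|\Omega|^{\gamma/n}$. In case {\rm (iii)}, $f\in\mathcal C^\gamma_{\rm loc}(\Omega)$ and $f$ is comparable to $|x-P_0|^\gamma$.
\end{thm}

Case (ii) is impossible outside this range of $p$. If $p\ge n$, solutions are positive \cite{DD}. If $p\le-1$ and $\Lambda(f)$ had interior points, the local bound $f\le C\dist(\cdot,\Lambda(f))$ would make the right-hand side non-integrable near $\Gamma(f)$. The positivity of $\vp$ cannot be dropped either, by the examples in \cite{JTX2}.

As the data vary, a body $\Lambda(f)$ may shrink to a point and disappear. The equation is affine invariant, so rescaling alone does not exclude that $\Lambda(f)$ becomes very eccentric on the way, and that the estimates are lost. Our second result is one estimate valid in all three cases. Restricting $f$ to $\{f<\min\vp\}$ and rescaling, we may take $\vp=1$.

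\begin{thm}\label{thm-uniform}
Let $n\ge2$ and $-1<p<n$. Let $f$ solve \eqref{MA} with $\vp=1$ in a convex domain of diameter at most $R$, and set
\[
r(P)=|\Lambda(f)|^{1/n}+f(P)^{1/\gamma}.
\]
The following hold with positive constants $c,C,\sigma$ depending only on $n,p,R$.
\begin{enumerate}[\rm (a)]
\item If $0<f(P)\le\frac12$, then
\[
|D^kg(P)|\le C^{k+1}\,k!\;r(P)^{\frac{2n}{n+1}-k}\qquad\text{for all }k\ge0.
\]
\item If moreover $f(P)\ge2\min f$, then $|Dg(P)|\ge c\,r(P)^{\frac{n-1}{n+1}}$, and the principal curvatures of the level set through $P$ lie between $c/r(P)$ and $C/r(P)$. In case {\rm (ii)} this holds on $\Gamma(f)$ as well.
\item $\|f\|_{\mathcal C^q(\{f\le1/2\})}\le C$. If $|\Lambda(f)|=0$, one may replace $q$ by $\gamma$.
\item In case {\rm (ii)} there is an ellipsoid $\mathcal E$ such that, with the origin at its center,
$\mathcal E\subset\Lambda(f)\subset(1+C|\Lambda(f)|^\sigma)\,\mathcal E$.
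\end{enumerate}
\end{thm}

To our knowledge, three things are new: analyticity up to the interface for $p\ne0$, even when $n=2$; the range $-1<p<0$; and the independence of the constants from $\Lambda(f)$. Unlike \cite{JTX1} and \cite{JMSTX}, we do not allow a variable coefficient in the equation. We also do not determine the best exponent $\sigma$.

For $p<0$ the comparison principle is not available, so all estimates are proved directly for weak solutions. Section \ref{sec-weak} derives an equation for the support function of the level sets and reduces both theorems to two a priori estimates. The first concerns a vanishing set of unit size. It is proved in three steps: gradient bounds in section \ref{sec-est}, $C^{2,\alpha}$ regularity in section \ref{sec-c2a}, and analyticity in section \ref{sec-an}. The second says that the level sets stay round at all larger scales. We prove it in section \ref{sec-stab}, by means of a \L ojasiewicz inequality for the monotone quantity of \cite{MS}, \cite{JMSTX}.

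\smallskip
{\bf Notation:}
\begin{itemize}
\item $\theta=q-1=\frac{1+p}{n-p}>0$ and $\beta=(n+1)\theta$.
\item $K_t=\{f\le t\}$, $\Lambda=\Lambda(f)$, $\Gamma=\Gamma(f)$ and $\Omega(f)=\Omega\setminus\Lambda$.
\item $\M_u$ is the Monge-Amp\`ere measure of a convex function $u$.
\item $\nabla$ and $\Delta$ are the covariant derivative and the Laplacian on $\Sp$, and $\av{\cdot}$ is the average over $\Sp$.
\item $A\approx B$ means $cA\le B\le CA$. Constants depend on $n,p,R$ unless stated otherwise.
\end{itemize}

\section{Weak solutions and the level set equation}\label{sec-weak}

\subsection{The concept of solution and two measure estimates}

\begin{definition}
A non-negative convex function $f$ is a solution if $\M_f=f^p\chi_{\{f>0\}}\,dx$. A rescaling of $f$ at height $t>0$ is a function $t^{-1}f(Ax+a)$ with $|\det A|=t^{n/\gamma}$. It is again a solution.
\end{definition}

We use the basic theory of Alexandrov solutions as in \cite{Fi}. Let $u$ be convex on a bounded convex domain $U\subset\R^d$. If $u=0$ on $\partial U$, then Alexandrov's estimate, in its Euclidean and affine invariant forms, reads
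\begin{equation}\label{alex}
\begin{split}
|u(x)|^d&\le C_d\,(\diam U)^{d-1}\dist(x,\partial U)\,\M_u(U),\\
|u(x)|^d&\le C_d\,\frac{\ell(x)}{\sup_U\ell}\,|U|\,\M_u(U),
\end{split}
\end{equation}
where $\ell$ is any affine function positive on $U$. For any boundary values, $\M_u\ge\lambda\,dx$ implies
\begin{equation}\label{vol}
\lambda\,|U|^2\le C_d\,(\osc_Uu)^d.
\end{equation}
A \emph{contact set} of $u$ is the set where $u$ agrees with a supporting affine function. The next result is due to Caffarelli \cite{C1}, \cite{C2}.

\smallskip
\noindent{\bf Theorem [C].} {\em Let $\det D^2u=\psi$ in $U$, with $0<\lambda\le\psi\le\lambda^{-1}$.

{\rm (a)} A contact set with more than one point has no extreme point in $U$.

{\rm (b)} If $u=0$ on $\partial U$, $0<\alpha<1$ and $U'\Subset U$, then $\|u\|_{C^{2,\alpha}(U')}$ is bounded in terms of $d$, $\alpha$, $\lambda$, $\|\psi\|_{C^\alpha}$, $\diam U$ and $\dist(U',\partial U)$.}

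\begin{lem}\label{lem-mass}
Let $f$ be a solution with $f\le t$ on a bounded convex domain $U$. Then, with $C=C(n,p)$,
\begin{gather}
|U|\le C\,(|U\cap\Lambda|+t^{n/\gamma}),\label{volume}\\
\M_f(U)\le C\,|U|^{\frac{n-1}{n+1}}\,t^{\frac{n(1+p)}{n+1}}.\label{mass}
\end{gather}
For \eqref{mass} it suffices that $f\ge0$ and $\M_f\le f^p\chi_{\{f>0\}}dx$.
\end{lem}

\begin{proof}
Suppose first that $f>0$ on $U$. If $p\le0$, \eqref{volume} follows from \eqref{vol}. If $p>0$, we argue as in \cite{JTX1}. After a unimodular affine map, $U\supset\overline{B_s}$ with $s\ge c|U|^{1/n}$. Then $c_*s^\gamma<t$, since otherwise comparison with $c_*|x|^\gamma$ would give $f(0)=0$.

In general, let $\mathcal E\subset U$ be the John ellipsoid. Either $\frac12\mathcal E\subset\Lambda$, or a hyperplane through a point of $\frac12\mathcal E$ cuts from $\mathcal E$ an open cap disjoint from $\Lambda$. This cap has volume at least $c|U|$, and the first case applies to it.

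For \eqref{mass} we may assume that $U$ lies in a ball of radius $C|U|^{1/n}$. The part of a convex hypersurface inside this ball has area at most $C|U|^{(n-1)/n}$. We split $U$ according to whether $|Df|\le\lambda$, and use the coarea formula:
\[
\M_f(U)\le|B_\lambda|+\frac1\lambda\int_{U\setminus\Lambda}f^p|Df|\,dx\le C\lambda^n+\frac C\lambda\,|U|^{\frac{n-1}n}t^{1+p}.
\]
It remains to optimize in $\lambda$.
\end{proof}

\subsection{Normalized solutions}

Let $\F_R$ be the class of solutions of \eqref{MA} with $\vp=1$, $\diam\Omega\le R$ and $\min f\le\frac12$. By \eqref{alex} and \eqref{mass}, they satisfy
\begin{equation}\label{bdry}
1-f\le C\dist(\cdot,\partial\Omega)^{1/n}.
\end{equation}
In particular they are uniformly Lipschitz on $K_t$ for each $t<1$. By convexity,
\begin{equation}\label{gradlow}
|Df|\ge(f-\min f)/R.
\end{equation}
For $f\in\F_R$ we set
\[
t_*=\max\{2\min f,\ |\Lambda|^{\gamma/n}\}.
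\]
If $t>0$ and $t_*\le t\le1$, then $|K_t|\approx t^{n/\gamma}$, with constants depending only on $n,p$. The upper bound is \eqref{volume}, and the lower bound follows from \eqref{alex} and \eqref{mass}. By John's lemma, some rescaling at height $t$, restricted to the set where it is less than $1$, belongs to $\F_{R_0}$ with $R_0=R_0(n,p)$. We call it a \emph{normalized rescaling}.

\begin{lem}\label{lem-c1}
Let $f\in\F_R$. Then $f\in C^1(\Omega)$, and $f$ is smooth with $D^2f>0$ in $\Omega(f)$. If $|\Lambda|=0$, then $\Lambda$ has at most one point.
\end{lem}

\begin{proof}
We first show that $\partial f=\{0\}$ on $\Lambda$. This is the tilting argument of \cite{C1}, with \eqref{mass} in place of an upper bound for the determinant. Suppose that $0\in\Lambda$ and that a linear function $\ell\ne0$ satisfies $\ell\le f$. Replace $\ell$ by its largest multiple with this property. Given $0<\e<\frac12$, there is then a point $x_1$ with $f(x_1)<(1+\e)\ell(x_1)$. Moving $x_1$ towards $0$, we may assume $0<\eta:=2\ell(x_1)<1$. Set
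\[
u=(1-\e)(f-\ell)+\e(f-\eta),\qquad U=\{u<0\}.
\]
Then $u\ge u(0)=-\e\eta$ and $x_1\in U$. On $U$ we have $f<\eta$ and $\ell+2\e\eta>0$. Using this last affine function in \eqref{alex}, and then \eqref{mass}, we get
\[
(\e\eta)^n\le C\e\,|U|^{\frac{2n}{n+1}}\eta^{\frac{n(1+p)}{n+1}}.
\]
On $\frac14U+\frac34x_1$ we have $\eta/8\le\ell\le f\le\eta$, so \eqref{vol} gives $\eta^p|U|^2\le C(\e\eta)^n$. Together these inequalities give $1\le C\e^{1/(n+1)}$, which is false for small $\e$.

It follows that a contact set through a point $P\in\Omega(f)$ does not meet $\Lambda$. If it had more than one point, Theorem [C](a) would place all its extreme points on $\partial\Omega$, and then $f(P)=1$. So $f$ is strictly convex in $\Omega(f)$, and it is smooth there by Theorem [C](b) and Schauder theory.

Finally, let $0\in\Lambda$ and $|\Lambda|=0$, so that $t_*=0$. Applying \eqref{bdry} to the normalized rescalings gives $K_{t/2}\subset(1-c)K_t$ for all $0<t\le1$. Hence $\Lambda=\{0\}$.
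\end{proof}

\begin{lem}\label{lem-int}
Let $f\in\F_R$ and $0<a<\frac34$. On $\{a\le f\le\frac34\}$ we have $D^2f\ge cI$ and $|D^kf|\le C^{k+1}k!$ for all $k$, with constants depending on $n,p,R,a$.
\end{lem}

\begin{proof}
Extend the members of $\F_R$ by $1$. By \eqref{bdry} and convexity they are equicontinuous. A uniform limit $f$ solves the equation in $\{0<f<1\}$. By \eqref{mass} it satisfies $\M_f(\{f<t\})\le Ct^{n(1+p)/(n+1)}$, so $\M_f(\Lambda)=0$. Thus $\F_R$ is compact up to translations.

By compactness and Lemma \ref{lem-c1}, there is a uniform $\eta>0$ with the following property. If $\ell$ is the tangent function at a point $P$ of $\{a\le f\le\frac34\}$, then $\{f<\ell+\eta\}\subset\{\frac a2<f<\frac78\}$. This section contains $B_c(P)$, and on it $f^p$ is uniformly Lipschitz and comparable to $1$. The lemma follows from Theorem [C](b) and the interior estimates for analytic elliptic equations \cite{Fr}.
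\end{proof}

\subsection{The level set equation and the a priori estimates}

Let $f\in\F_R$. We write \eqref{pressure} as $f=t(g)$, so that
\[
t'(z)=qt/z,\qquad zt''=\theta t',\qquad (t')^n=zt^p.
\]
Define $z_1$ and $z_*$ by $t(z_1)=\frac12$ and $t(z_*)=t_*$. Let $h(\xi,z)$, $\xi\in\Sp$, be the support function of $\{g\le z\}$, and set
\[
v=h_z,\qquad b=\nabla^2h+hI,\qquad S=\det b.
\]
The eigenvalues of $b$ are the principal radii of $\{g=z\}$. The point of this level set with outer normal $\xi$ is $x=h\xi+\nabla h$. There $|Dg|=1/v$ and $Df=t'\xi/v$. With $\omega=\theta-zv_z/v$ we find
\[
dx=b\,d\xi+(v\xi+\nabla v)\,dz,\qquad
d(Df)=\frac{t'}v\Big(d\xi+\Big(\frac{\omega\,dz}z-\frac{\nabla v\cdot d\xi}v\Big)\xi\Big).
\]
The two Jacobians are $vS$ and $(t'/v)^n\omega/z$. So for $z>\min g$ the equation becomes
\begin{equation}\label{LS}
\omega=\theta-\frac{zv_z}v=v^{n+1}S.\tag{LS}
\end{equation}
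In terms of $W=v^{-n-1}=|Dg|^{n+1}$, it reads
\begin{equation}\label{W}
zW_z+\beta W=(n+1)S.
\end{equation}
The scalar product of $dx$ and $d(Df)$ gives the affine invariant metric
\begin{equation}\label{AM}
ds^2=\frac{f_{ij}\,dx_idx_j}f=q\Big(\frac{b_{ij}\,d\xi_id\xi_j}{zv}+\omega\,\frac{dz^2}{z^2}\Big).\tag{AM}
\end{equation}
Computing the length of $df/f$ in this metric, we obtain
\begin{equation}\label{omega}
\omega=\frac{qf}{f^{ij}f_if_j},\qquad (f^{ij})=(D^2f)^{-1}.
\end{equation}

We can now state the two a priori estimates.

\begin{thm}[Analytic estimate]\label{thm-an}
Let $f\in\F_R$, and assume that $\Lambda$ contains a ball of radius $\rho$. On $\{0<f\le\frac12\}$,
\[
|Dg|\ge c,\qquad cI\le b\le CI,\qquad |D^kg|\le C^{k+1}k!\quad(k\ge0),
\]
with constants depending on $n,p,R,\rho$. The function $h$ is analytic up to $z=0$, $\Gamma$ is analytic, and $g|_{\Omega(f)}$ extends analytically across $\Gamma$.
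\end{thm}

\begin{thm}[Roundness]\label{thm-round}
Let $f\in\F_R$. Then $\diam K_t\le Ct^{1/\gamma}$ for $t_*\le t\le1$, and part {\rm (d)} of Theorem \ref{thm-uniform} holds.
\end{thm}

\subsection{Existence of solutions and proof of the main results}

We assume Theorems \ref{thm-an} and \ref{thm-round} for now.

\begin{proof}[Proof of Theorem \ref{thm-uniform}]
There is nothing to prove unless $f\in\F_R$. Let $0<f(P)\le\frac12$ and $t=\min\{1,2\max(f(P),t_*)\}$, so that $t^{1/\gamma}\approx r(P)$. By Theorem \ref{thm-round}, the dilation $\tilde f(x)=t^{-1}f(t^{1/\gamma}x)$, restricted to $\{\tilde f<1\}$, belongs to $\F_{R'}$ with $R'=R'(n,p,R)$. At the point $\tilde P$ corresponding to $P$ we have $\tilde f\le\frac12$ and $|\Lambda(\tilde f)|^{1/n}+\tilde f^{1/\gamma}\approx1$.

If $\tilde f(\tilde P)\ge c$, we apply Lemma \ref{lem-int} and \eqref{gradlow}. Otherwise $\Lambda(\tilde f)$ contains a ball of radius $c$, and we apply Theorem \ref{thm-an}. Since $\gamma/q=2n/(n+1)$, scaling back gives (a) and (b).

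As $g\le Cr^{2n/(n+1)}$, part (a) and the chain rule give
\[
|D^jf|\le C_j\,f\,\big(r^{\frac{n-1}{n+1}}/g\big)^j\le C_j\,\delta^{\kappa-j},\qquad\delta:=f^{1/\kappa}.
\]
Here $\kappa=q$, and we may take $\kappa=\gamma$ if $|\Lambda|=0$. The case $j=1$ shows that $\delta$ is Lipschitz on $K_{1/2}$. Write $\kappa=k+\alpha$ with $0<\alpha\le1$. Then $f\in C^k$, with all derivatives up to order $k$ vanishing on $\Lambda$. If $|P-P'|\ge c\,\delta(P)$, then $|D^kf(P)|+|D^kf(P')|\le C|P-P'|^\alpha$. Otherwise $\delta\approx\delta(P)$ on the segment $PP'$, and
\[
|D^kf(P)-D^kf(P')|\le C\delta(P)^{\alpha-1}|P-P'|\le C|P-P'|^\alpha.
\]
This proves (c). Part (d) is contained in Theorem \ref{thm-round}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
For small $\e>0$ choose a bounded continuous function $F_\e$ with $F_\e=0$ on $(-\infty,\e]$, $0\le F_\e(t)\le t^p$ for $t>0$, and $F_\e(t)=t^p$ on $[2\e,\max\vp]$. Schauder's fixed point theorem gives a convex solution of $\det D^2f_\e=F_\e(f_\e)$ with boundary values $\vp$. By \eqref{alex}, $f_\e\ge\e$, so \eqref{mass} applies and the total masses are bounded. Hence
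\[
\vp_*-C\dist(\cdot,\partial\Omega)^{1/n}\le f_\e\le\vp_*,
\]
where $\vp_*$ is the convex envelope of $\vp$. A subsequence converges uniformly, and the limit is a solution, as in the proof of Lemma \ref{lem-int}. Uniqueness for $p\ge0$ follows from the comparison principle.

Now let $f$ be any solution. If $\Lambda\ne\emptyset$, a rescaling at height $\min\vp$ belongs to some $\F_R$. Lemma \ref{lem-c1} gives the three cases and shows that $Df=0$ on $\Lambda$. Theorems \ref{thm-uniform}, \ref{thm-an} and \ref{thm-round} give all the assertions near $\Lambda$. The criterion for case (ii) is \eqref{volume} with $U=\Omega$.

It remains to show that $f$ is strictly convex, and hence analytic, in all of $\Omega(f)$. If not, then as in Lemma \ref{lem-c1}, $f$ agrees with a supporting function $\ell$ on a chord $P_1P_2$ of $\Omega$. Since $\vp\in C^2$, we have $0\le f-\ell\le Cs^2$ on $\partial\Omega\cap B_s(P_1)$, and hence on the convex hull of this set and $P_2$. The hull has volume at least $cs^{n-1}$, and $f^p\ge c$ on it for small $s$. This contradicts \eqref{vol} as $s\to0$.
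\end{proof}

\section{Optimal Gradient Estimates}\label{sec-est}

In sections \ref{sec-est}--\ref{sec-an} we assume that $f\in\F_R$ and $B_\rho(0)\subset\Lambda$, and constants may also depend on $\rho$. We begin with the upper bound for $|Dg|$.

\begin{lem}\label{lem-up}
For $0<z\le z_1$ we have $v\ge c$.
\end{lem}

\begin{proof}
Use $s=z^\beta$ as a variable and let $Y=sW$. By \eqref{W}, $Y_s=S/\theta$. Since $Y$ is a constant multiple of $|Df|^{n+1}$, it tends to $0$ uniformly as $s\to0$, by Lemma \ref{lem-c1}. Let $N=\max W(\cdot,z_1)\le C$. If $Y-Ns$ is positive somewhere, it has an interior maximum. At that point $v(\cdot,z)$ is minimal, so $b_z=\nabla^2v+vI>0$. Thus $Y_{ss}=S_s/\theta>0$, a contradiction. Hence $W\le N$.
\end{proof}

For the lower bound we adapt the auxiliary function of Tso \cite{Ts}.

\begin{lem}\label{lem-low}
For $0<z\le z_1$ we have $v\le C$.
\end{lem}

\begin{proof}
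Let $\lambda=zv/(h-\rho/2)$ and $d=h(\xi,z)-h(\xi,0)$. The support function of $K_t$ is concave in $t$, so $zv\le qd$. The cap $K_t\cap\{x\cdot\xi>h(\xi,0)\}$, $t=t(z)$, misses $\Lambda$ and contains a ball of radius $cd$. By \eqref{volume}, $d\le Ct^{1/\gamma}$. Hence there is $z_2\ge c$ such that $\lambda\le\theta/2$ for $z\le z_2$. For $z\ge z_2$ the lemma follows from \eqref{gradlow}.

For small $\e>0$, consider on $\Sp\times(\e,z_2]$ the function
\[
G=\log\frac v{h-\rho/2}-\frac{\log a}{n+1},\qquad a(z)=\frac{\theta z^\beta}{z^\beta-\e^\beta}\ge\theta.
\]
It tends to $-\infty$ as $z\to\e$, and $G\le C$ at $z=z_2$. Suppose that its maximum is attained at an interior point. A prime will denote $z\partial_z$. By \eqref{LS},
\[
\frac{a'}a=(n+1)(\theta-a),\qquad
\frac{\omega'}\omega=(n+1)(\theta-\omega)+\frac{S'}S,\qquad
\frac{\lambda'}\lambda=1+\theta-\omega-\lambda,
\]
and $G'=a-\omega-\lambda$. So at the maximum $\omega=a-\lambda\in[a/2,a]$. Maximality in $\xi$ gives $z\nabla^2v\le\lambda\nabla^2h$, that is, $b'\le\lambda(b-\frac\rho2I)$. Therefore
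\[
S'/S\le\lambda\big(n-1-\tfrac\rho2\tr b^{-1}\big).
\]
We insert these relations in $a'-\omega'-\lambda'\le0$ and divide by $\lambda$. The result is
\[
\tfrac\rho2\,\omega\tr b^{-1}\le na+2n\omega+1-n\theta\le C\omega.
\]
Hence $S\ge c$ and $v^{n+1}=\omega/S\le Ca$ at this point. So $G\le C$ everywhere, and we let $\e\to0$.
\end{proof}

These two bounds control the sections of $f$, and through them the second derivatives.

\begin{lem}\label{lem-omega}
There is $z_3\ge c$ such that for $0<z\le z_3$ we have $\omega\approx1$ and $S\approx1$, and the gradients of $\omega$ and $v$ in the metric \eqref{AM} are bounded by $C$.
\end{lem}

\begin{proof}
Let $f(P)=t$. Let $\xi$ be the normal and $\ell$ the tangent function at $P$, and let $k(s)$ be the support function of $K_s$ in the direction $\xi$. Then $k$ is concave, and $k'(s)\approx s^{1/q-1}$ for $s\le\frac12$ by the two preceding lemmas. As $q>1$, there is a constant $N$ with $k'(t/N)\ge2k'(t)\ge4k'(Nt)$, provided $4Nt\le1$. On $\{f=s\}$ we have
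\[
f-\ell\ge\int_t^s\Big(1-\frac{k'(\tau)}{k'(t)}\Big)d\tau.
\]
Therefore
\[
U:=\{f<\ell+t/(2N)\}\subset\{t/(2N)<f<2Nt\}.
\]
By \eqref{alex} and \eqref{vol}, $|U|\approx t^{n/\gamma}$, and there is a rescaling $\tilde f(x)=t^{-1}f(P+Ax)$ for which $U$ becomes a set $\tilde U$ with $B_c\subset\tilde U\subset B_C$. On $\tilde U$ we have $\tilde f\approx1$, so $\tilde f^p$ has uniform interior Lipschitz bounds. By Theorem [C](b) on a smaller section and Schauder theory, $D^2\tilde f(0)\ge cI$ and the derivatives of $\tilde f$ at $0$ up to order three are bounded. Also $|D\tilde f(0)|\ge c$. Otherwise $\tilde f>\tilde f(0)$ on $\partial\tilde U$, and $f$ would have a positive minimum. The assertions on $\omega$ now follow from the invariant formula \eqref{omega}, and $S=\omega v^{-n-1}\approx1$.

On $U$ we have $|Df|\le C|Df(P)|$, so $U$ contains the ball of radius $ct/|Df(P)|$ about $P$. Thus $\|A^{-1}\|\le C|Df(P)|/t$, and $f|D^2f|\le C|Df|^2$ at $P$. The squared gradients of $\log|Df|$ and $\log f$ in \eqref{AM} are $ff_{ij}f_if_j/|Df|^4$ and $q/\omega$. Both are bounded, and $v$ is a constant multiple of $f^{1-1/q}/|Df|$.
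\end{proof}

\section{$C^{2,\alpha}$-Regularity}\label{sec-c2a}

The aim of this section is the following estimate.

\begin{thm}\label{thm-c2a}
The function $v$ extends continuously to $z=0$. There is $\alpha\in(0,1)$, depending on $n,p,R,\rho$, such that for $0\le z\le z_3$ we have $cI\le b\le CI$ and, with norms taken on $\Sp$,
\begin{gather*}
\|h(\cdot,z)\|_{C^{2,\alpha}}+\|v(\cdot,z)\|_{C^\alpha}\le C,\\
\|h(\cdot,z)-h(\cdot,0)\|_{C^{2,\alpha}}+\|v(\cdot,z)-v(\cdot,0)\|_{C^\alpha}+\|zv_z(\cdot,z)\|_{C^\alpha}\le Cz^\alpha.
\end{gather*}
\end{thm}

We work in flat coordinates. Given a point of $\Sp$, which we call the pole, rotate it to $-e_n$ and set
\[
H(y,z)=\sqrt{1+|y|^2}\;h(\xi,z),\qquad\xi=\frac{(y,-1)}{\sqrt{1+|y|^2}},\quad y\in\R^{n-1}.
\]
Then $H$ is convex and uniformly Lipschitz in $y$, and
\[
H_{ij}\,dy_idy_j=(1+|y|^2)^{\frac12}\,b_{ij}\,d\xi_id\xi_j,\qquad
\det D_y^2H=(1+|y|^2)^{-\frac{n+1}2}S.
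\]
So \eqref{LS} takes the form
\begin{equation}\label{flat}
\theta H_z-zH_{zz}=H_z^{n+2}\det D_y^2H=\omega H_z.
\end{equation}
Let $w$ be $\omega$ or $v$. Integrating the gradient bound of Lemma \ref{lem-omega} along a segment and using the Cauchy-Schwarz inequality, we get
\begin{equation}\label{half}
|w(y,z)-w(y',z)|^2\le\frac Cz\,(y-y')\cdot\big(D_yH(y,z)-D_yH(y',z)\big).
\end{equation}
If $\ell$ is affine and $\det A=r^{(n-1)/2}$, the change
\begin{equation}\label{scale}
H\longmapsto r^{-1}\big(H(Ay,rz)-\ell(Ay)\big)
\end{equation}
preserves \eqref{flat}, \eqref{half} and the values of $H_z$ and $\omega$.

\begin{lem}\label{lem-sec}
There is $r_0\in[c,z_3]$ such that $\{H(\cdot,z)<\ell+r_0\}\subset B_1$ whenever $0\le z\le z_3$ and $\ell$ supports $H(\cdot,z)$ at $y=0$.
\end{lem}

\begin{proof}
The functions $H(\cdot,z)$ and their limits are convex on $\R^{n-1}$, with Monge-Amp\`ere measure comparable to $(1+|y|^2)^{-(n+1)/2}dy$. By Theorem [C](a), a contact set with more than one point has no extreme point. It then contains a line, which forces the measure to vanish. So all these functions are strictly convex, and the lemma follows by compactness.
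\end{proof}

We next bound the oscillation of $v$ near the interface. The use of powers of the normal derivative as sub-solutions goes back to \cite{DL}. Here we have no curvature bounds yet, so we work on sections.

\begin{lem}\label{lem-holder}
There is a uniform $\alpha\in(0,1)$ such that, for $0<z,z'\le z_3$,
\[
|v(\xi,z)-v(\xi',z')|\le C\,(|\xi-\xi'|+z+z')^\alpha.
\]
\end{lem}

\begin{proof}
Let $u=H_z$, $(H^{ij})=(D^2_yH)^{-1}$ and
\[
\Lc=z\partial_z^2+(1+\beta)\partial_z+\omega u\,H^{ij}\partial_{ij}.
\]
Differentiating \eqref{flat} in $z$ gives
\[
\Lc u=(n+2)\frac{zu_z^2}u\ge0,\qquad
\Lc(u^{-n-1})=(n+1)(n+2)\,\frac{\omega H^{ij}u_iu_j}{u^{n+2}}\ge0.
\]
Let $\ell$ support $H(\cdot,0)$ at $0$, and set $\Sigma_r=\{H(\cdot,0)<\ell+r\}$ and $Q_r=\Sigma_r\times(0,r]$. We claim that, for a uniform $\delta>0$,
\begin{equation}\label{decay}
\osc_{Q_{\delta r}}u\le(1-c)\osc_{Q_r}u,\qquad0<r\le r_0.
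\end{equation}
Since $B_{cr}\subset\Sigma_r$ and the pole is arbitrary, the lemma follows by iteration.

By \eqref{alex} and \eqref{vol}, a change \eqref{scale} reduces the claim to the case $r=1$, $\ell=0$, $B_c\subset\Sigma_1\subset B_C$. By Lemma \ref{lem-sec}, its matrix $A$ is bounded and $u\approx1$ on $Q_1$. For some $C_1\ge1$ we have on $Q_1$
\[
0\le H(y,z)-H(y,0)\le C_1z,\qquad \Lc H=zu_z+(1+\beta)u+(n-1)\omega u\le C_1.
\]
Set $\delta=1/(40C_1)$.

We first show that $\Lc$ is uniformly elliptic on $\mathcal D=\Sigma_{3/4}\times(\delta/2,2\delta)$. By \eqref{alex}, $\Sigma_{0.9}$ is at distance at least $c$ from $\partial\Sigma_1$, so $D_yH$ is bounded on it. By \eqref{half}, $\det D_y^2H=\omega u^{-n-1}$ is bounded in $C^{1/2}(\Sigma_{0.9})$ for $\delta/2<z<2\delta$. For these $z$ we also have
\[
\Sigma_{0.85}\subset\{H(\cdot,z)<0.9\}\subset\Sigma_{0.9}.
\]
So Theorem [C](b) gives $cI\le D_y^2H\le CI$ on $\mathcal D$.

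Let $u_-$ and $u_+$ be the infimum and the supremum of $u$ on $Q_1$. Both $u_+-u$ and $u_-^{-n-1}-u^{-n-1}$ are non-negative super-solutions of $\Lc$, and the second is comparable to $u-u_-$. One of them, call it $w$, is at least $c(u_+-u_-)$ on half of a fixed small ball about $(0,\delta)$. The weak Harnack inequality \cite[Theorem 9.22]{GT} in $\mathcal D$ gives
\[
w\ge\kappa:=c\,(u_+-u_-)\qquad\text{on }\Sigma_{1/2}\times\{\delta\}.
\]
On $\Sigma_{1/2}\times(0,\delta]$ the function $\phi=\frac14(1+z/\delta)-H$ satisfies $\Lc\phi\ge0$ and $\phi\le1$, and it is non-positive on the lateral boundary. Moreover $\Lc z^{-\beta}=0$. The maximum principle gives $w+\e z^{-\beta}\ge\kappa\phi$ for every $\e>0$. Since $\phi\ge\frac15$ on $Q_\delta$, we get $w\ge\kappa/5$ there, which proves \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-c2a}]
Regard $\log v$ as a function of $\log z$. Its first derivative is $\theta-\omega$, and its second derivative is bounded by Lemma \ref{lem-omega}. Its oscillation on $[\log z-1,\log z]$ is at most $Cz^\alpha$. By interpolation, $|\omega-\theta|\le Cz^{\alpha/2}$. Together with Lemma \ref{lem-holder} and \eqref{half}, this gives for $w=v$ and $w=\omega$, with $d=|\xi-\xi'|$,
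\[
|w(\xi,z)-w(\xi',z)|\le C\min\{(d+z)^{\alpha/2},(d/z)^{1/2}\}\le Cd^{\alpha/4}.
\]
So $S(\cdot,z)=\omega v^{-n-1}$ is uniformly H\"older continuous. Theorem [C](b), on the sections of Lemma \ref{lem-sec}, bounds $h(\cdot,z)$ in $C^{2,\alpha/4}$. Then $S\ge c$ gives $b\ge cI$. Finally, $h-h(\cdot,0)$, $v-v(\cdot,0)$ and $zv_z=v(\theta-\omega)$ are uniformly $O(z^{\alpha/2})$. The remaining estimate follows by interpolation, with a smaller $\alpha$.
\end{proof}

\section{Analyticity}\label{sec-an}

We prove analyticity first in $y$ and then in $z$. Let $\nu=\alpha/2$, and let $\mathbb T=(\R/8\mathbb Z)^{n-1}$, which we regard as containing $B_3$. Let $Y$ be the Banach algebra of continuous functions $e$ on $\mathbb T\times[0,1]$ with $\sup_z\|e(\cdot,z)\|_{C^\nu}<\infty$. Let $X$ be the Banach space of functions $w$ with
\[
w,\ D_yw,\ D_y^2w,\ w_z,\ zw_{zz}\in Y.
\]
Since $w_z$ is bounded, $zw_{zz}$ vanishes at $z=0$.

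\begin{lem}\label{lem-lin}
Let $L=z\partial_z^2+\beta\partial_z+a^{ij}\partial_{ij}$, where $(a^{ij})$ is a constant matrix between $cI$ and $CI$. Then $w\mapsto(Lw,w(\cdot,1))$ is an isomorphism from $X$ onto $Y\times C^{2,\nu}(\mathbb T)$, whose inverse has norm at most $C$.
\end{lem}

\begin{proof}
Subtracting a function of $y$, we may take $w(\cdot,1)=0$. Let $e=Lw$ satisfy $\|e\|_Y\le1$, and let $P_s$ be the heat semigroup of $a^{ij}\partial_{ij}$. For fixed $y,i,j$, the function $U(s,z)=\partial_sP_sw_{ij}$ satisfies
\[
|zU_{zz}+\beta U_z+U_s|=|\partial_s\partial_{ij}P_se|\le Cs^{\frac\nu2-2}.
\]
It vanishes at $z=1$ and as $s\to\infty$. For $C'$ large, $Z=\pm U-C's^{\nu/2-1}$ satisfies $zZ_{zz}+\beta Z_z+Z_s>0$. At a positive maximum of $Z$ on $[s_0,\infty)\times[0,1]$, $s_0>0$, all three terms would be non-positive. Hence $|U|\le C's^{\nu/2-1}$.

The seminorm $[\phi]_{C^\nu}$ is equivalent to $\sup_{s>0}s^{1-\nu/2}\|\partial_sP_s\phi\|_\infty$ (see \cite{Ta}). Since $D_yw$ and $D_y^2w$ have mean zero, they are therefore bounded in $Y$. The formula
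\[
w_z(y,z)=\int_0^1\tau^{\beta-1}(e-a^{ij}w_{ij})(y,\tau z)\,d\tau
\]
and the equation now give $\|w\|_X\le C$.

For existence, suppose first that $e$ is a trigonometric polynomial in $y$. For each mode the last formula is a Volterra equation
\[
w'(z)=\int_0^1\tau^{\beta-1}(e+\lambda w)(\tau z)\,d\tau,\qquad\lambda\ge0,
\]
which is solvable for any value of $w(0)$. The homogeneous solution with $w(0)=1$ is at least $1$, so we can arrange $w(1)=0$. The Fej\'er means of a general $e$ are bounded in $Y$ and converge in the norm with exponent $\nu/2$. The estimate, used with both exponents, lets us pass to the limit.
\end{proof}

The next proof uses the parameter method of Angenent \cite{An} and Koch \cite{Ko}.

\begin{lem}\label{lem-tan}
For $0\le z\le c$, $H(\cdot,z)$ extends holomorphically to $\{y\in\mathbb C^{n-1}:|y|<c\}$. The extension is bounded by $C$ and continuous in $(y,z)$.
\end{lem}

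\begin{proof}
Write \eqref{flat} as
\[
G(H):=zH_{zz}-\theta H_z+H_z^{n+2}\det D_y^2H=0.
\]
Since $\omega=\theta$ at $z=0$, freezing $H_z$ and $D_y^2H$ at $(0,0)$ turns the linearization $DG(H)$ into an operator $L$ as in Lemma \ref{lem-lin}. Make the change \eqref{scale} with $A=\sqrt r\,I$ and $\ell$ tangent to $H(\cdot,0)$ at $0$. By Theorem \ref{thm-c2a}, the coefficients of $DG(H)-L$ are then $O(r^{\alpha/2})$ in $C^\alpha(B_3)$, uniformly for $0\le z\le1$.

Choose $\zeta\in C_c^\infty(B_1)$ with $\zeta(0)=1$, and $\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$. Fix $r\ge c$ so small that the conclusion of Lemma \ref{lem-lin} holds for $L+\eta\,(DG(H)-L)$. For small $s\in\R^{n-1}$ set
\[
\Phi_s(y,z)=(y+\zeta(y)s,z),\qquad w^s=H\circ\Phi_s-H,\qquad G_s(U)=G(U\circ\Phi_s^{-1})\circ\Phi_s.
\]
The function $w^s$ is supported in $B_1\times[0,1]$, and $\|w^s\|_X\le C|s|^\nu$ by Theorem \ref{thm-c2a}. It satisfies $\mathcal G(s,w^s)=0$, where
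\[
\mathcal G(s,w)=\big(\eta\,G_s(H+w)+(1-\eta)Lw,\ \ w(\cdot,1)-w^s(\cdot,1)\big).
\]
The expression $G_s(U)$ is a polynomial in $U_z$, $zU_{zz}$, $D_yU$, $D_y^2U$, with coefficients smooth in $y$ and holomorphic in $s$. The function $H(\cdot,1)$ describes a fixed positive level set, so it has uniform analytic bounds by Lemma \ref{lem-int} and \eqref{gradlow}. Hence $\mathcal G$ is a bounded holomorphic map from $\{|s|<c\}\times\{\|w\|_X<1\}$ to $Y\times C^{2,\nu}$, all spaces being complexified. Moreover $\mathcal G(0,0)=0$ and $\|D_w\mathcal G(0,0)^{-1}\|\le C$.

By the implicit function theorem, including its uniqueness part, $s\mapsto w^s\in X$ has a bounded holomorphic extension to a complex ball of uniform radius. Since $w^s(0,z)=H(s,z)-H(0,z)$, the lemma follows.
\end{proof}

\begin{lem}\label{lem-normal}
There is $T\ge c$ such that $h$ is smooth on $\Sp\times[0,T]$ and, for every pole and $0\le z\le T$,
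\[
|\partial_y^\kappa\partial_z^kH(0,z)|\le C^{|\kappa|+k+1}\,|\kappa|!\,k!\qquad\text{for all }\kappa,k.
\]
\end{lem}

\begin{proof}
Integrating \eqref{W}, with $W$ bounded, gives
\begin{equation}\label{integral}
V:=H_z^{-n-1}=(n+1)\int_0^1\tau^{\beta-1}\det D_y^2H(y,\tau z)\,d\tau.
\end{equation}
By Lemma \ref{lem-tan}, all $y$-derivatives of $H$ are continuous up to $z=0$ near $y=0$. If they are $C^k$ in $z$, then \eqref{integral} shows that they are $C^{k+1}$. So $H$ is smooth.

For small $r,\e,T$ to be chosen, set
\[
\|e\|_N=\sum_{k\le N}\sum_\kappa\frac{\kappa!\,(2k)!}{(|\kappa|+2k)!}\,r^{|\kappa|}\e^{2k}\sup_{0\le z\le T}\frac{|\partial_y^\kappa\partial_z^ke(0,z)|}{\kappa!\,k!}.
\]
Let $\|e\|_N^*$ be the same sum with the additional factor $2k+1$. For multi-indices $\mu$, the weight $\mu!/|\mu|!$ is submultiplicative, and so is $2k+1$. By the Leibniz rule, both expressions are submultiplicative. Let
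\[
m_N=\sum_{i,j}\|H_{ij}-H_{ij}(0,0)\|_N.
\]
Theorem \ref{thm-c2a} and Lemma \ref{lem-tan} give $m_0\le C(T^\alpha+r)$.

Suppose that $m_N\le\delta\le1$. Applying $\partial_z^k$ to \eqref{integral} produces the factor $\int_0^1\tau^{\beta+k-1}d\tau=1/(\beta+k)$. Hence $\|V-V(0,0)\|_N^*\le C\delta$, with $C$ independent of $N,r,\e,T$. Fix $\delta$ so that $C\delta\le V(0,0)/2$. The binomial series for $H_z=V^{-1/(n+1)}$ then gives $\|H_z\|_N^*\le C$.

The term of index $(\kappa,k+1)$ in $\|H_{ij}\|_{N+1}$ equals $2\e^2/r^2$ times the term of index $(\kappa+e_i+e_j,k)$ in $\|H_z\|_N^*$. Therefore
\[
m_{N+1}\le m_0+C\e^2/r^2.
\]
Choose $T$ and $r$ so that $m_0\le\delta/2$, and then $\e$ so that $C\e^2/r^2\le\delta/2$. By induction, $m_N\le\delta$ and $\|H_z\|_N^*\le C$ for all $N$. Since $(|\kappa|+2k)!\le2^{|\kappa|+2k}|\kappa|!\,(2k)!$, this gives the stated bounds for $k\ge1$. For $k=0$ they follow from Lemma \ref{lem-tan}.
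\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-an}]
By Lemma \ref{lem-normal}, $h$ is analytic on $\Sp\times[0,T]$ with uniform bounds, and it continues analytically to $z>-c$. The map $(\xi,z)\mapsto h\xi+\nabla h$ has Jacobian $vS\ge c$, and at $z=0$ it is the inverse Gauss map of $\Gamma$. So its inverse is analytic with uniform bounds in a neighborhood of $\Gamma$ of uniform size. In $\Omega(f)$, the $z$-component of this inverse is $g$. Lemma \ref{lem-low} and Theorem \ref{thm-c2a} give the bounds for $|Dg|$ and $b$. Away from $\Gamma$ we use Lemma \ref{lem-int} and \eqref{gradlow}.
\end{proof}

\section{Stability: the level sets stay round}\label{sec-stab}

In this section $f\in\F_R$ is arbitrary, and we prove Theorem \ref{thm-round}. Let $(S^{ij})$ be the cofactor matrix of $b$, and set $\Hc u=S^{ij}(\nabla_{ij}u+u\delta_{ij})$. This operator is symmetric, and $\Hc h=(n-1)S$. We need three classical facts, due to Minkowski and Hilbert, to Blaschke and Deicke, and to Blaschke and Santal\'o respectively (see \cite[sections 7.6 and 10.5]{Sc}).

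\smallskip
\noindent{\bf Theorem [G].} {\em Let $h$ be smooth, with $b>0$.

{\rm (a)} If $\av{uS}=0$, then $\av{u\Hc u}\le0$, with equality only if $u$ is linear.

{\rm (b)} If $h>0$ and $h^{n+1}S=1$, then $h(\xi)=|A\xi|$ for some $A\in SL(n)$.

{\rm (c)} $\av{S^{n/(n+1)}}^{n+1}\le\av{hS}^{n-1}$, with equality only for ellipsoids.}

\smallskip
Define
\[
E(h,v)=\frac{n-1}n\log\av{hS}-\log\av{vS}-\frac1n\log\av{v^{-n}}.
\]
This is unchanged if we add a linear function to $h$, or multiply $h$ and $v$ by any two positive constants. It is also unchanged if we compose their $1$-homogeneous extensions with the same element of $SL(n)$. So $E(z):=E(h(\cdot,z),v(\cdot,z))$ and $D(z):=zE_z$ take the same values at corresponding levels of all rescalings of $f$. The next lemma is the monotonicity formula of \cite{MS}, \cite{JMSTX}, in which we keep both remainder terms.

\begin{lem}\label{lem-mono}
Let $\bar\omega=\av{vS}/\av{v^{-n}}$, $\lambda=\av{vS}/\av{hS}$ and $u=v-\lambda h$. Then
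\[
\av{vS}\,D=\av{(\omega-\bar\omega)^2v^{-n}}-z\av{u\Hc u}\ge0.
\]
\end{lem}

\begin{proof}
With a prime for $z\partial_z$, \eqref{LS} gives $v'=(\theta-\omega)v$ and $\omega v^{-n}=vS$. Hence
\begin{gather*}
\av{hS}'=nz\av{vS},\qquad \av{v^{-n}}'=n\av{vS}-n\theta\av{v^{-n}},\\
\av{vS}'=\theta\av{vS}-\av{\omega^2v^{-n}}+z\av{v\Hc v}.
\end{gather*}
Since $\av{uS}=0$, we have $\av{v\Hc v}=(n-1)\lambda\av{vS}+\av{u\Hc u}$. The identity follows, and the sign comes from Theorem [G](a).
\end{proof}

The main step is the following \L ojasiewicz inequality.

\begin{lem}\label{lem-loj}
If $z>0$ and $z_*\le z\le z_1$, then $|E|\le C$ and $|E|\le CD$, with $C=C(n,p)$.
\end{lem}

\begin{proof}
Pass to a normalized rescaling at height $2t(z)$. Our level set becomes $\{f=\frac12\}$, and $\min f\le\frac14$. Place the origin inside it. By Lemma \ref{lem-int} and \eqref{gradlow}, the pair $(h,v)$ lies in a fixed compact subset of $C^\infty(\Sp)^2$ on which $b\ge cI$ and $v\ge c$. So $|E|\le C$, and we may assume that $D$ is small.

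We have $-\av{u\Hc u}=\av{S^{ij}u_iu_j-S^{ii}u^2}$. By Theorem [G](a), Rellich's theorem and compactness, this is at least $c\min_a\|u-a\cdot\xi\|_{L^2}^2$. Thus for some $a\in\R^n$,
\begin{equation}\label{gap}
\|v-\lambda h-a\cdot\xi\|_{L^2}+\|v^{n+1}S-\bar\omega\|_{L^2}\le C\sqrt D.
\end{equation}
After a translation, and after multiplying $h$ and $v$ by constants comparable to $1$, we have $a=0$ and $\lambda=\bar\omega=1$. Then
\begin{equation}\label{gap2}
\|v-h\|_{L^2}+\|h^{n+1}S-1\|_{L^2}\le C\sqrt D.
\end{equation}

By compactness and Theorem [G](b), a bounded element of $SL(n)$ makes $h$ as close to $1$ in $C^3$ as we wish, provided $D$ is small. The derivative of $B\mapsto|e^B\xi|$ at $0$ maps the trace-free symmetric matrices isomorphically onto the spherical harmonics of degree two. So, by a further element of $SL(n)$ near the identity, we can make $w=h-1$ orthogonal to these harmonics. Both changes preserve \eqref{gap2}, up to the constant. Now
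\[
h^{n+1}S-1=(\Delta+2n)w+O(w^2+|\nabla^2w|^2),
\]
and the kernel of $\Delta+2n$ consists exactly of the harmonics of degree two. Hence
\[
\|w\|_{H^2}\le C\sqrt D+C\|w\|_{C^2}\|w\|_{H^2},
\]
and therefore $\|w\|_{H^2}+\|v-1\|_{L^2}\le C\sqrt D$.

Finally $E(1,1)=0$, and the first variation of $E$ at $(1,1)$ is
\[
(n-1)\av w-\big(\av{v-1}+(n-1)\av w\big)+\av{v-1}=0.
\]
So $|E|\le C(\|w\|_{H^2}^2+\|v-1\|_{L^2}^2)\le CD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-round}]
We may assume that $t_*$ is small. Otherwise the diameter bound is trivial, and (d) follows from John's lemma. As in the \L ojasiewicz-Simon method \cite{Si}, Lemma \ref{lem-loj} bounds a length. Indeed, $E$ is monotone, $D=0$ almost everywhere on $\{E=0\}$, and $\sqrt D\le CD/\sqrt{|E|}$ elsewhere. Hence
\begin{equation}\label{length}
\int_{z_*}^{z_1}\sqrt D\;\frac{dz}z\le C\int_{-C}^C\frac{dE}{\sqrt{|E|}}\le C.
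\end{equation}

Let $J(z)$ be the covariance matrix of the body $\{g\le z\}$, scaled to have determinant $1$. In the normalized coordinates of Lemma \ref{lem-loj}, $J\approx I$, and $J_z$ is a linear function of the normal speed $v$, bounded by $C\|v\|_{L^2}$. This linear function vanishes on $\lambda h+a\cdot\xi$, because dilations and translations do not change $J$. By \eqref{gap},
\[
-C\sqrt D\,J\le zJ_z\le C\sqrt D\,J.
\]
These inequalities are affine invariant, so they hold in the original coordinates. By \eqref{length}, $J(z)\approx J(z_1)$ for $z_*<z\le z_1$. Moreover $J(z_1)\approx I$, since $K_{1/2}$ has diameter at most $R$ and volume at least $c$. A convex body is comparable to its ellipsoid of inertia, so $\diam K_t\le C|K_t|^{1/n}\le Ct^{1/\gamma}$ for $t_*\le t\le\frac12$. For $t\ge\frac12$ the bound is trivial.

Now let $|\Lambda|>0$. By Theorem \ref{thm-an}, $E$ is continuous up to $z=0$, where $v^{n+1}S=\theta$. So by Theorem [G](c),
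\begin{equation}\label{E0}
E(0)=\frac{n-1}n\log\av{hS}-\frac{n+1}n\log\av{S^{\frac n{n+1}}}\ge0.
\end{equation}
Thus $0\le E\le CzE_z$ on $[z_*,z_1]$, and $E(0)\le E(z_*)\le Cz_*^c$.

In a normalized rescaling at height $2t_*$ we have $|\Lambda|\approx1$. By Theorem \ref{thm-an}, $h(\cdot,0)$ then lies in a compact subset of $C^\infty$ on which $b\ge cI$. By the equality case of Theorem [G](c), an affine map brings it to the form $1+w$, with $w$ small in $C^2$. As before, we can make $w$ orthogonal to the harmonics of degree two and, by a dilation and a translation, to those of degree zero and one. Expanding \eqref{E0} to second order gives
\[
E(0)=\frac{\av{(\Delta+n-1)w\cdot(\Delta+2n)w}}{2(n+1)}+O\big(\|w\|_{C^2}\|w\|_{H^2}^2\big)\ge c\,\|w\|_{H^2}^2.
\]
By interpolation, $\|w\|_\infty\le CE(0)^c$. Since $z_*$ is a constant multiple of a positive power of the original volume $|\Lambda|$, part (d) follows.
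\end{proof}

This completes the proofs of Theorems \ref{thm-main} and \ref{thm-uniform}. Lemma \ref{lem-loj} also extends the classification of entire solutions in \cite{JMSTX} to negative exponents.

\begin{corollary}
Let $-1<p<n$, and let $f$ be a solution on $\R^n$ with $\Lambda$ bounded or empty. Then $f$ is radial after a unimodular affine change of variables.
\end{corollary}

\begin{proof}
By \eqref{volume} all the sets $K_t$ are bounded, so Lemma \ref{lem-loj} holds for all $z>z_*$. A positive value of $E$ would make $E$ unbounded as $z\to\infty$. Hence $E\le0$.

We also have $E\ge0$. In case (i), $E$ tends to $0$ at the non-degenerate minimum of $f$. In case (ii) we use \eqref{E0}. In case (iii), a negative value would make $E$ unbounded as $z\to0$.

So $D\equiv0$. By Lemma \ref{lem-mono} and Theorem [G], each level set is an ellipsoid with some center $a(z)$, and $h_z=\lambda(z)(h-a(z)\cdot\xi)$. The right-hand side is even in $\xi$, so $a$ is constant and the ellipsoids are homothetic.
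\end{proof}

\end{document}
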